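\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\la}{\lambda}
\newcommand{\vep}{\varepsilon}

\begin{document}
\title[Progressions in the range of planar random walk]{The longest arithmetic progression\\ in the range of planar random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_n$ be the number of terms in the longest arithmetic progression contained in the range of an $n$-step simple random walk on $\Z^2$. We show that $A_n=n^{1-1/\sqrt2}(\log n)^{3/\sqrt2-2+o(1)}$ in probability, and that horizontal segments already achieve this length.
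\end{abstract}
\maketitle

\section{Introduction}

Let $(S_k)_{k\ge0}$ be simple random walk on $\Z^2$. Denote by $A_n$ the largest $M$ for which $\{S_0,\dots,S_n\}$ contains a progression $x,x+d,\dots,x+(M-1)d$ with $d\ne0$, and by $H_n$ the same quantity under the restriction $d=(1,0)$. Dembo, Peres and Rosen \cite{DPR} showed that the largest disc inside the range has radius $n^{1/4+o(1)}$. Together with the size of the diameter of the range, this gives almost surely
\begin{equation}\label{eq:old}
n^{1/4+o(1)}\le H_n\le A_n\le n^{1/2+o(1)} .
\end{equation}
Pemantle \cite{Pe} proved that planar Brownian motion covers no line segment, and noted that the probability of covering $\{1,\dots,N\}\times\{0\}$ in $N^2$ steps decays faster than any power of $N$. We know of no improvement of either exponent in \eqref{eq:old}.

We determine the growth exponent of $A_n$ and $H_n$, together with its logarithmic correction. Set
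\[
\alpha:=1-\frac1{\sqrt2}=0.2928\ldots,\qquad \beta:=\frac3{\sqrt2}-2=0.1213\ldots
\]

\begin{theorem}\label{thm:main}
For every $\vep>0$,
\[
\lim_{n\to\infty}\PP\Big(n^{\alpha}(\log n)^{\beta-\vep}\le H_n\le A_n\le n^{\alpha}(\log n)^{\beta+\vep}\Big)=1 .
\]
\end{theorem}

\noindent
In particular, the longest covered segment is polynomially longer than the diameter of any covered disc, and a free choice of the common difference gains at most a factor $(\log n)^{o(1)}$.

\subsection{Background and discussion}
The longest progression in a uniformly random subset of $\{1,\dots,N\}$ has logarithmic length; see Benjamini, Yadin and Zeitouni \cite{BYZ}. For Brownian traces the question was taken up by Benjamini and Kozma \cite{BeKo}. They showed that the maximal length is five in $\mathbb R^3$ and is unbounded in the plane, and they asked about three-term progressions in the range of lattice walks. Kosenko, Medina and Yavicoli \cite{KMY} extended the Brownian results to general configurations. Theorem \ref{thm:main} is the quantitative lattice counterpart of the planar statement.

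The problem combines two extremal questions: how heavily can a disc be visited, and how heavily must it be visited for a given subset to be covered? The leading orders for thick points and for covering the torus were found in \cite{DPRZ1} and \cite{DPRZ2}, and the idea of matching two such thresholds is that of \cite{DPR}. The logarithmic correction to the cover time is due to Belius and Kistler \cite{BeKi}, and on the lattice to Abe \cite{Abe}. Tightness was proved for the cover time of the sphere in \cite{BRZ}, and for Brownian thick points by Rosen \cite{Ro}. These works adapt Bramson's barrier method \cite{Br} to excursion counts. Propositions \ref{prop:upper}(c) and \ref{prop:lower} below are a weak lattice form of the result of \cite{Ro}, which we prove in the form that we need.

In place of excursion counts we use the conditional mean of the local time given the endpoints of the excursions. Its Brownian analogue appears in A\"id\'ekon, Hu and Shi \cite{AHS}, and at the centre of a disc it amounts to the excursion count corrected by the angular defect of Dembo, Rosen and Zeitouni \cite{DRZ}. Our treatment of the extreme scales by finitely many short steps is a variant of Kistler's coarse graining \cite{Ki}.

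The new feature is the choice among segments. A disc contains very many of them, and the best one is covered appreciably earlier than a fixed one. This changes the logarithmic correction, and it is the reason that $\beta$ is positive.

\subsection{High level description of the proof}
Write $L\approx\frac12\log n$ and $\la=\log L$.
\newline$\bullet$ \textbf{Step I.} The \emph{height} of a disc is the square root of the conditional mean just mentioned. When the radius shrinks by a factor $e^t$, the height changes by $z$ with probability about $e^{-z^2/t}$. An exact identity, Lemma \ref{lem:exact}, provides martingales from which all our barrier estimates follow by optional stopping.
\newline$\bullet$ \textbf{Step II.} The highest disc of radius $e^m$ has height about $\sqrt2(L-m)-\la/\sqrt2$.
\newline$\bullet$ \textbf{Step III.} In a disc of height $m-v$, a segment of length $e^m$ has about $e^{2v}/L$ unvisited sites.
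\newline$\bullet$ \textbf{Step IV.} Filling $k$ such sites by detours costs $e^{-O(k)}$, and the disc has $e^{cL}$ conditionally independent rows. So some row is covered when $e^{2v}/L\ll L$.
\newline$\bullet$ \textbf{Step V.} When $e^{2v}/L\gg L$, a given progression is covered with conditional probability much smaller than $e^{-4L}$, and a union bound applies.

The threshold is therefore $v=\la$, and the critical length is $e^{m_L}$, where
\begin{equation}\label{eq:mL}
m_L:=(2-\sqrt2)L+\beta\la\qquad\text{solves}\qquad \sqrt2(L-m_L)-\frac{\la}{\sqrt2}=m_L-\la .
\end{equation}

\subsection{Structure of the paper}
Section \ref{sec:outline} reduces Theorem \ref{thm:main} to four propositions, and Section \ref{sec:prelim} carries out Step I. Step II occupies Sections \ref{sec:upper} and \ref{sec:lower}. Steps V and IV, each with the half of Step III that it needs, are in Sections \ref{sec:none} and \ref{sec:row}. The barrier estimates are proved in Appendix \ref{sec:barrier}.

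\subsection{Notation}
Throughout, $L$ is a large integer, $\la=\log L$, and \emph{whp} means with probability tending to one as $L\to\infty$. We fix $\vep\in(0,\frac14)$ and set
\[
\gamma:=\vep/200,\qquad j:=\lfloor\gamma\la\rfloor,\qquad K:=\lceil 30/\gamma^2\rceil .
\]
The positive constants $c,C$ may change from line to line and may depend on $\vep$. All error terms are uniform in the discs, points and systems involved. A \emph{net} of a set is always a subset of it.

\section{Proof of Theorem \ref{thm:main}: reduction to four propositions}\label{sec:outline}

\subsection{Discs, excursions and heights}
A \emph{disc of level $s$} is a set $B=\{y\in\Z^2:|y-z|<e^s\}$ with $z\in\Z^2$. Levels are integers, no smaller than a large constant $r_0$. The \emph{core} of $B$ is $\{|y-z|\le e^s/50\}$, and $B'\prec B$ means that $B'\subset\{|y-z|\le 0.4e^s\}$. A \emph{$B$-excursion} begins when a path enters $\{|y-z|<e^s/2\}$ and ends when it next leaves $B$.

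A \emph{system} in $B$ is a finite, possibly empty, list of independent $B$-excursions of simple random walk, the $i$-th conditioned to start at $u_i$ and end at $v_i$. Given a system in $B$ and pairwise disjoint discs $B'\prec B$, their \emph{exterior} is the $\sigma$-algebra generated by the paths after each $B'$-excursion is replaced by its two endpoints. For one disc we denote it by $\F_{B'}$. The probability of a path is proportional to $4^{-\text{length}}$. Hence, given the exterior, the excursions of these discs form independent systems.

Let $G_B$ be $\pi/2$ times the Green function of the walk killed on leaving $B$, and let $K_B(u,\cdot)$ be the exit distribution from $u$. For a system in $B$ and $x$ in the core, define the \emph{weights} and the \emph{height}
\[
\psi_i(x):=\frac{G_B(u_i,x)K_B(x,v_i)}{K_B(u_i,v_i)},\qquad h_B(x):=\Big(\sum_i\psi_i(x)\Big)^{1/2}.
\]
The Green function asymptotics, the Harnack inequality and the difference estimates for harmonic functions \cite[Section 6.3]{LL} give a constant $C_0\ge3$ such that, for $x,y$ in the core,
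\begin{equation}\label{eq:psi}
C_0^{-1}\le\psi_i(x)\le C_0,\qquad |\psi_i(x)-\psi_i(y)|\le C\psi_i(x)\frac{|x-y|}{e^s},\qquad G_B(x,x)=s+O(1).
\end{equation}
In particular, a height of order at most $L$ changes by $o(1)$ when $x$ moves by $e^s/L^2$. We set $g_0:=2C_0$ and take $r_0$ so large that always $G_B(x,x)\ge g_0$.

For each $s$, tile $\Z^2$ by \emph{squares of level $s$}, of side $\lfloor e^s/150\rfloor$, and choose a point in each. The \emph{standard disc} $B_s(x)$ is the disc of level $s$ centred at the point chosen in the square of $x$. We write $h_s(x):=h_{B_s(x)}(x)$. The point $x$ is within $e^s/100$ of the centre of $B_s(x)$. If $x$ is in the core of a disc $B$ of level $s$, then $B_r(x)\prec B$ for all $r<s$. We split the standard discs of each level into a bounded number of \emph{classes}, each consisting of pairwise disjoint discs.

\subsection{The four propositions}
Start a walk at a fixed entrance point of $\{|y|<e^L/2\}$ and stop it on leaving $\{|y|<e^L\}$. We call this the \emph{stopped walk}. Given its exit point, it is a system with one excursion. Let $D:=\{|x|\le e^{L-10}\}$ and let $\mathcal T$ be the event that the stopped walk visits $\{|x|\le e^{L-20}\}$, so that $\PP(\mathcal T)\ge c$. The first three propositions concern the stopped walk.

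\begin{proposition}\label{prop:upper}
Whp the following hold for all $x\in D$ and all levels $s<L$.
\newline(a) $h_s(x)\le\sqrt2(L-s)+3\la$.
\newline(b) If $|s-m_L|\le\la^2$, $h_s(x)\ge\sqrt2(L-s)-3\la$ and $|y-x|\le e^s/\la^2$, then $|h_{B_s(x)}(y)-h_s(x)|\le3$.
\newline(c) If $|s-m_L|\le\la^2$, then $h_s(x)\le\sqrt2(L-s)-(\frac1{\sqrt2}-\gamma)\la$.
\end{proposition}

\begin{proposition}\label{prop:lower}
Let $s=\lfloor m_L-\vep\la\rfloor$. On $\mathcal T$, apart from an event of probability $o(1)$, some $x\in D$ has $h_s(x)\ge\sqrt2(L-s)-(\frac1{\sqrt2}+\vep)\la$.
\end{proposition}

\begin{proposition}\label{prop:none}
Whp the stopped walk covers no progression of $M:=\lceil e^{m_L+\vep\la}\rceil$ terms contained in $\{|x|\le2e^{L-20}\}$.
\end{proposition}

\begin{proposition}\label{prop:row}
Consider a system in a disc $B$ of level $s\in[L/2,L]$, and a square $\mathcal Q$ of side $\lfloor e^s/\la^2\rfloor$ in its core. If $s-(1-\vep)\la\le h_B(x)\le s+4\la$ for all $x\in\mathcal Q$, then whp the system covers some row of $\mathcal Q$.
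\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega=\log\log\log n$. If $L=\frac12\log n+O(\omega)$, then $e^{m_L}=n^\alpha(\log n)^{\beta+o(1)}$.

For the upper bound take $L=\lceil\frac12\log n+\omega\rceil$, so that whp $\max_{k\le n}|S_k-S_0|\le e^{L-20}$. The strong Markov property at the first visit to $\{|x|\le e^{L-20}\}$ and Proposition \ref{prop:none} give
\[
\PP(\mathcal T)\,\PP\Big(A_n\ge M,\ \max_{k\le n}|S_k-S_0|\le e^{L-20}\Big)\to0 .
\]
Hence $\PP(A_n\ge M)\to0$.

For the lower bound take $L=\lfloor\frac12\log n-\omega\rfloor$ and $s$ as in Proposition \ref{prop:lower}. By that proposition, Proposition \ref{prop:upper}(a),(b) and \eqref{eq:mL}, with probability at least $\PP(\mathcal T)-o(1)$ some standard disc of level $s$ satisfies the hypothesis of Proposition \ref{prop:row}. For each class, condition on its exterior and apply Proposition \ref{prop:row} to the first such disc in the class, if there is one. It follows that the stopped walk covers a horizontal segment of $\lfloor e^s/\la^2\rfloor$ sites with probability at least $c$.

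Now cut $(S_k)$ into consecutive pieces that are translates of independent copies of the stopped walk. Each has mean duration $O(ne^{-2\omega})$, so whp $\lfloor e^\omega\rfloor$ of them are completed by time $n$. Thus $H_n\ge\lfloor e^s/\la^2\rfloor$ whp. Since $\vep$ is arbitrary, the theorem follows.
\end{proof}

\section{Preliminaries: an exact identity, tails and short steps}\label{sec:prelim}

\subsection{An auxiliary variable}
For weights $\psi=(\psi_i)$ in $(0,C_0]$ and $t\ge C_0$, let $Q(\psi,t)$ be the law of $V=\sum_i\xi_ie_i$. Here the \emph{marks} $\xi_i$ are Bernoulli with parameter $p_i=\psi_i/t$, the $e_i$ are exponential with mean $t$, and all are independent. With $\Phi_\psi(\mu):=\prod_i(1+\mu\psi_i)$,
\begin{equation}\label{eq:mgf}
\E e^{\theta V}=\Phi_\psi\Big(\frac{\theta}{1-\theta t}\Big),\qquad\theta<1/t .
\end{equation}

\begin{lemma}\label{lem:exact}
Consider a system in $B$, a disc $B'\prec B$ and a point $x$ in both cores. Let $\psi$ and $\psi'$ be the weights at $x$ of the $B$-excursions and of the $B'$-excursions, and let $g\ge C_0$. If $V$ has conditional law $Q(\psi',g)$ given $\F_{B'}$, then $V$ has law $Q(\psi,t)$, where $t=G_B(x,x)-G_{B'}(x,x)+g$.
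\end{lemma}

\begin{proof}
Write $G,G'$ for the two Green functions at $(x,x)$. Attach to each visit to $x$ an independent exponential time of mean $\pi/2$, and let $\ell$ be the total. The $i$-th $B$-excursion hits $x$ with probability $\psi_i/G$, and if so it spends there an exponential time of mean $G$. So $\ell$ has law $Q(\psi,G)$. For the same reason its conditional law given $\F_{B'}$ is $Q(\psi',G')$. By \eqref{eq:mgf} with $\mu=\theta/(1-\theta G')$,
\begin{equation}\label{eq:mobius}
\E\,\Phi_{\psi'}(\mu)=\Phi_\psi\Big(\frac{\mu}{1-\mu(G-G')}\Big)
\end{equation}
for $\mu\in(-1/G',0)$. On the complex disc $|\mu+1/C_0|<1/C_0$ we have $|\Phi_{\psi'}|\le1$. Both sides of \eqref{eq:mobius} are therefore analytic there, and the identity extends to $\mu\in(-2/C_0,0)$. Taking $\mu=\theta/(1-\theta g)$ with $\theta<0$ identifies the Laplace transform of $V$.
\end{proof}

Let $h,h'$ be the two heights at $x$. Since $h'^2=\E[V|\F_{B'}]$, we have $\E h'^2=h^2$. Jensen's inequality gives $\E e^{\theta h'^2}\le\E e^{\theta V}\le\exp(\theta h^2/(1-\theta t))$. Chernoff's bound at $y^2$, with $\theta=(1-h/y)/t$, then yields for $z\ge0$ and $\sigma\in\mathbb R$
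\begin{equation}\label{eq:tail}
\PP\big(\pm(h'-h)\ge z\big)\le e^{-z^2/t},\qquad \E e^{2\sigma(h'-h)}\le(1+4|\sigma|\sqrt t\,)\,e^{\sigma^2t},
\end{equation}
the second bound following from the first by integration. Both also hold with $\sqrt V$ in place of $h'$, for any $V$ of law $Q(\psi,t)$. When applying them to $h'$ we take $g=g_0$.

\subsection{Chains}
Fix a system in a disc $B$ of level $s\le L$, a point $x$ in its core, a level $s'<s$ and $g\in[g_0,L]$. The associated \emph{chain} is $B,B_{s-1}(x),\dots,B_{s'}(x)$. For its disc of level $r$, write $\F_r$, $\psi^{(r)}$, $h_r$ and $G_r$ for the exterior, the weights, the height and the Green function at $x$. Set
\[
t_r:=G_r-G_{s'}+g=r-s'+g+O(1).
\]
Let $V$ have conditional law $Q(\psi^{(s')},g)$ given $\F_{s'}$. By Lemma \ref{lem:exact}, its conditional law given $\F_r$ is $Q(\psi^{(r)},t_r)$. Processes indexed by $r$ always run in the direction of decreasing $r$.

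Let $\mathcal J$ be the event that two consecutive terms of $h_s,\dots,h_{s'}$ differ by at least $\la^{2/3}$. When $g$ is bounded, we append $\sqrt V$ to this list. For $|\sigma|\le2$,
\begin{equation}\label{eq:jump}
\E\big[e^{2\sigma(\sqrt V-h_s)};\mathcal J\big]\le\exp\big(\sigma^2t_s-c\la^{4/3}\big).
\end{equation}
Indeed, there are $O(L)$ positions for the jump. By \eqref{eq:tail}, the jump contributes a factor $e^{-c\la^{4/3}}$, and the parts before and after it together contribute at most $CLe^{\sigma^2t_s}$.

\subsection{Short steps}
\begin{lemma}\label{lem:tilt}
Let $V$ have law $Q(\psi,t)$ with $t\ge g_0$ and $\sum_i\psi_i=h^2$. Suppose that $h\ge6C_0$, $y\ge h/2$ and $|y-h|\le3t$. Then, with $w=C\sqrt{ty/h}$,
\[
\PP\big(|\sqrt V-y|\le w\big)\ge\exp\big(-(y-h)^2/t-Cw\big).
\]
\end{lemma}

\begin{proof}
Let $z=y/h$ and tilt the law by $e^{\theta V}$, where $\theta=(y-h)/(yt)$. The marks then have parameters $p_iz/(1+p_i(z-1))$ and the exponentials have mean $tz$. Here $|p_i(z-1)|\le3C_0/h\le\frac12$. So the tilted mean of $V$ is $y^2+O(yz)$ and the tilted variance is at most $4tzy^2$. Since $z\le Ct$, the event $|V-y^2|\le yw$ has tilted probability at least $\frac12$. On this event $|\sqrt V-y|\le w$ and $\theta V\le y(y-h)/t+3w$. The claim follows, because
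\[
\E e^{\theta V}=\prod_i\big(1+p_i(z-1)\big)\ge\exp\big(h(y-h)/t-9C_0\big).\qedhere
\]
\end{proof}

We shall use a standard lower tail bound, which follows from $e^{-u}\le1-u+u^2/2$ for $u\ge0$. If $Z_i\ge0$ are independent, $\sum\E Z_i\ge\mu$ and $\E Z_i^2\le\kappa\,\E Z_i$, then
\begin{equation}\label{eq:conc}
\PP\Big(\sum Z_i\le\mu/2\Big)\le e^{-\mu/(8\kappa)} .
\end{equation}

\begin{lemma}\label{lem:short}
Consider any system in a disc $B^*$ of level greater than $s$, where $s\ge r_0+j$. Let $\pi$ be a measure on its core that gives mass at most $C$ to each square of level $s$. Let $\rho\in[0,2]$, $W\ge e^{5j}$ and $W':=W\exp(-\rho^2j-\la^{0.95})$. Each of the following implications fails with probability at most $\exp(-L^{\gamma/2})$:
\begin{align*}
\pi\{x:h_s(x)\ge a\}\ge W\ &\Longrightarrow\ \pi\{x:h_{s-j}(x)\ge a+\rho j\}\ge W' &&(a\ge\la^{1/4}),\\
\pi\{x:h_s(x)\le a\}\ge W\ &\Longrightarrow\ \pi\{x:h_{s-j}(x)\le a-\rho j\}\ge W' &&(a\ge10\la).
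\end{align*}
\end{lemma}

\begin{proof}
We first show that on $\{h_s(x)\ge a\}$,
\begin{equation}\label{eq:onept}
\PP\big(h_{s-j}(x)\ge a+\rho j\,\big|\,\F_{B_s(x)}\big)\ge\exp(-\rho^2j-C\la^{0.9}).
\end{equation}
Deleting excursions only lowers heights, so we may assume that $h_s(x)=a+O(1)$. Apply Lemma \ref{lem:tilt} to the chain from $s$ to $s-j$, with $g=g_0$ and $y=a+\rho j+\la^{0.9}$. Here $w\le C\la^{7/8}$. By \eqref{eq:tail}, the event $|\sqrt V-h_{s-j}(x)|\ge\la^{0.9}/2$ has probability at most $2e^{-c\la^{1.8}}$, and \eqref{eq:onept} follows.

If $\pi\{h_s\ge a\}\ge W$, then the discs of some class carry mass at least $cW$ of this set. For each class, this event is measurable with respect to its exterior, and we condition on that exterior. The variables
\[
Z_B=\pi\{x:B_s(x)=B,\ h_{s-j}(x)\ge a+\rho j\}
\]
are then independent and bounded by $C$. The first implication follows from \eqref{eq:onept} and \eqref{eq:conc}, with $\mu\ge L^{\gamma-o(1)}$. For the second, add independent excursions instead of deleting some, and take $y=a-\rho j-\la^{0.9}$.
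\end{proof}

\subsection{Rare events near high points}
\begin{lemma}\label{lem:rare}
For the stopped walk, let $B^*$ be a standard disc of some point of $D$, with level $s^*<L$. Let $x$ be in its core and let $0<s^*-s\le C\la$. If $\PP(\mathcal A\,|\,\F_{B^*})\le\eta$, then
\[
\PP\big(\mathcal A,\ h_s(x)\ge a\big)\le L^{C}\eta^{1/2}\exp\big(2(L-s)-2\sqrt2\,a\big).
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and \eqref{eq:tail}, $\E[e^{2\sqrt2(h_s(x)-h_{B^*}(x))};\mathcal A\,|\,\F_{B^*}]\le L^C\eta^{1/2}$. By \eqref{eq:tail} again, $\E e^{2\sqrt2h_{B^*}(x)}\le CLe^{2(L-s^*)}$. Now use Markov's inequality.
\end{proof}

\section{Upper bounds and regularity of heights: Proof of Proposition \ref{prop:upper}}\label{sec:upper}

(a) In the intersection of $D$ with each square of level $s$, take a net of mesh $e^s/L^2$. This gives at most $CL^4e^{2(L-s)}$ points. By \eqref{eq:tail}, each has height above $\sqrt2(L-s)+3\la-1$ with probability at most $Ce^{-2(L-s)}L^{-6\sqrt2}$. Sum over points and levels, and use \eqref{eq:psi}.

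(b) Let $x$ be a point of this net and $B=B_s(x)$. Let $y$ belong to a net of the core of $B$ with the same mesh, and suppose $|x-y|\le2e^s/\la^2$. Put $B^*=B_{s+\lceil3\la\rceil}(x)$ and
\[
\Gamma:=h_B(x)^2-h_B(y)^2,\qquad \mathcal A:=\{h_{B^*}(x)\le2L,\ |\Gamma|>L\}.
\]
Condition on $\F_{B^*}$ and assume that $h_{B^*}(x)\le2L$. Then $\E\Gamma=h_{B^*}(x)^2-h_{B^*}(y)^2$, which is $o(1)$ by \eqref{eq:psi}.

Let $\Gamma_i$ and $X_i$ be the contributions of the $i$-th $B^*$-excursion to $\Gamma$ and to $h_B(x)^2$. The $\Gamma_i$ are independent, and $|\Gamma_i|\le C\la^{-2}X_i$ by \eqref{eq:psi}. Lemma \ref{lem:exact}, applied to that excursion alone, and Jensen's inequality give $\E X_i^k\le k!\,\psi_i(x)t^{k-1}$ with $t\le4\la$. Hence for $k\ge2$,
\[
\sum_i\E|\Gamma_i|^k\le k!\,\frac{CL^2}{\la^3}\Big(\frac C\la\Big)^{k-2},
\]
and Bernstein's inequality gives $\PP(\mathcal A\,|\,\F_{B^*})\le e^{-c\la^3}$.

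There are at most $L^Ce^{2(L-s)}$ pairs $(x,y)$ at level $s$. By Lemma \ref{lem:rare}, whp $\mathcal A$ occurs for no pair with $h_s(x)\ge\sqrt2(L-s)-3\la-1$, at any of the levels considered. For such pairs $h_s(x)\ge L/2$, so on the event in (a) we get $|h_B(x)-h_B(y)|\le2$. Passing from the nets to all points by \eqref{eq:psi} proves (b).

(c) Use nets of mesh $e^s/\la^2$ instead, which have $O(\la^4e^{2(L-s)})$ points in total. If (a) and (b) hold but (c) fails at level $s$, then some net point has height at least $\sqrt2(L-s)-(\frac1{\sqrt2}-\gamma)\la-3$ and obeys (a) at all levels. By Lemma \ref{lem:ascent}(a), a given point does so with probability at most $e^{-2(L-s)}L^{-2\sqrt2\gamma+o(1)}$. The sum over net points and over the $O(\la^2)$ levels tends to zero. \qed

\section{Existence of a high disc: Proof of Proposition \ref{prop:lower}}\label{sec:lower}

For a level $r$ and a \emph{deficit} $b$, set
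\[
W_r(b):=e^{-2r}\,\#\{x\in D:h_r(x)\ge\sqrt2(L-r)-b\}.
\]
We propagate a lower bound on $W_r(b)$ through a bounded number of steps, each of which fails with probability $o(1)$.

\emph{The first step.} Let $r=L-6j-1$. On $\mathcal T$ the walk visits at least $ce^{6j}$ squares of level $r+1$ inside $D$, and the standard disc of each of them has an excursion. Let $x$ lie in such a square. By the Harnack inequality, that excursion contains at least $T$ excursions of $B_r(x)$ with conditional probability at least $e^{-CT}$. Take $T=\lceil C_0\la^{1/2}\rceil$, which forces $h_r(x)\ge\la^{1/4}$. Conditioning on the exterior of each class and using \eqref{eq:conc}, we get
\begin{equation}\label{eq:start}
\log W_r(b)\ge6j-o(\la)\qquad\text{for}\quad b=\sqrt2(6j+1)-\la^{1/4}.
\end{equation}

\emph{Short steps.} Let $|\eta|\le2\la/K$ and $W\ge e^{5j}$. Apply Lemma \ref{lem:short} with $\rho=\sqrt2-\eta/j$ and with $\pi$ equal to $e^{-2r}$ times counting measure on $D$. It gives
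\begin{equation}\label{eq:shortup}
W_r(b)\ge W\ \Longrightarrow\ W_{r-j}(b+\eta)\ge W\exp\big(2\sqrt2\,\eta-\eta^2/j-\la^{0.95}\big).
\end{equation}
Over $K$ such steps, the terms $\eta^2/j$ add up to at most $j$.

\emph{The long step.} Suppose that $r-r'\in[L/10,L]$, that $a:=\sqrt2(L-r)-b\in[\la,C\la]$, and that $W\ge L^{5.5}$. We claim that
\begin{equation}\label{eq:longup}
W_r(b)\ge W\ \Longrightarrow\ W_{r'}(b+2\la^{2/3})\ge cL^{-2}W .
\end{equation}
Condition on the exterior of a class of level $r$. For each of its discs $B$, let $\mathcal S_B$ be the set of $x\in D$ with $B_r(x)=B$ and $h_r(x)\ge a$. For each such $x$, delete excursions until the height at $x$ is $a+O(1)$. For the resulting subsystem form the chain from $r$ to $r'$ with $g=g_0$, using fresh marks and exponentials for each $x$. Let $E_x$ be the event of Lemma \ref{lem:ascent}(b), with variable $V_x$ and target $y_x$. Then $\PP(E_x)\ge cL^{-2}e^{-2(r-r')}$, and $E_x$ implies that $x$ is counted in $W_{r'}(b+2\la^{2/3})$.

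For $x\ne x'$ in $\mathcal S_B$, let $l=\lfloor\log|x-x'|\rfloor-2$. Given $x$, at most $Ce^{2r'}$ points $x'$ have $l<r'$. If $l\ge r'$, then $B_l(x)$ and $B_l(x')$ are disjoint, and we condition on their joint exterior. The barrier in $E_{x'}$ at level $l$ and \eqref{eq:tail} give
\[
\PP(E_x\cap E_{x'})\le\PP\big(\sqrt{V_x}\ge y_x\big)\,Ce^{-2(l-r')}\le CL^2e^{-2(l-r')}\PP(E_x).
\]
There are $O(e^{2l})$ points $x'$ for each $l$. So $Z_B=e^{-2r'}\sum_{x\in\mathcal S_B}\mathbf 1_{E_x}$ satisfies $\E Z_B^2\le CL^3\,\E Z_B$. For a class that carries a fixed fraction of $W$, we apply \eqref{eq:conc} with $\mu=cL^{-2}W$ and obtain \eqref{eq:longup}.

\emph{Conclusion.} In \eqref{eq:start} we have $\log W_r(b)-2\sqrt2\,b\ge-18j-o(\la)$. Make $K$ equal short steps that raise the deficit to $2\la$. The bound on $\log W$ stays above $6j-o(\la)$, and ends above $4\sqrt2\la-19j-o(\la)>5.5\la$. The height is now $\sqrt2(K+6)j-2\la+O(1)$, so we can make the long step to level $s+Kj$. Finally, make $K$ equal short steps that lower the deficit to $(\frac1{\sqrt2}+\vep)\la$. Throughout these last steps, and in particular at level $s$,
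\[
\log W\ge2\sqrt2\Big(\frac1{\sqrt2}+\vep\Big)\la-2\la-20j-o(\la)\ge5j .
\]
So \eqref{eq:shortup} applies at each of them, and the final set is not empty. \qed

\section{Excluding every long progression: Proof of Proposition \ref{prop:none}}\label{sec:none}

\subsection{An unvisited term within one disc}
\begin{lemma}\label{lem:hole}
Let $P$ be a progression whose difference has norm $e^\delta$. Consider a system in a disc $B$ of level $s\le L$, with $t:=s-\delta\ge L/5$. Let $\mathcal S$ be a set of points of $P$ in the core at which $h_B\le t+3\la$. Then some point of $\mathcal S$ is unvisited with probability at least $|\mathcal S|e^{-t}L^{-7-o(1)}$.
\end{lemma}

\begin{proof}
Put $s'=\lceil\delta\rceil+r_0$ and $r_1=s'+\lceil\la^4\rceil$. Cut $P$ into consecutive blocks of diameter about $e^{r_1-4}$, and keep a suitable residue class of blocks modulo a large constant. At the cost of a constant factor in $|\mathcal S|$, we may thus assume that no distance within $\mathcal S$ lies in $[e^{r_1-3},e^{r_1+3}]$.

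For each $x\in\mathcal S$, add independent excursions, fresh for each $x$, until the height at $x$ is $t+3\la+O(1)$. For this enlarged system form the chain from $s$ to $s'$ with $g=g_0$, so that $t_r=r-\delta+O(1)$. An excursion of the last disc hits $x$ with probability $\psi_i/G_{s'}\le\psi_i/g_0$. We can therefore choose the marks so that every excursion which hits $x$ is marked. Then $U_x:=\{V=0\}$ implies that $x$ is unvisited. Let $E_x\subset\widehat E_x$ be the events of Lemma \ref{lem:descent}(b), and set $Z=\sum_{x\in\mathcal S}\mathbf 1_{U_x\cap E_x}$. Then $\E Z\ge|\mathcal S|e^{-t}L^{-7-o(1)}$.

For $y\ne x$ let $r=\lfloor\log|x-y|\rfloor-2$. Given $x$, boundedly many $y$ have $r<s'$, and $O(e^{r-\delta})$ points $y$ correspond to each $r\ge s'$. In the latter case, $U_x$ and $U_y$ are independent given the joint exterior of $B_r(x)$ and $B_r(y)$. If $r<r_1$, then $B_r(y)\prec B_{r_1}(x)$ by our assumption on distances, so $\widehat E_x$ is measurable with respect to this exterior. By \eqref{eq:onE} applied to $y$,
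\[
\PP(U_x\cap E_x\cap U_y\cap E_y)\le Ce^{-(r-\delta)}\times
\begin{cases}L^{-3}\,\PP(U_x),&r\ge r_1,\\ \PP(U_x\cap\widehat E_x),&r<r_1.\end{cases}
\]
Lemma \ref{lem:descent}(b) gives $\PP(U_x)\le CL\,\PP(U_x\cap\widehat E_x)$. So the sum over $y$ is at most $C\la^4\PP(U_x\cap\widehat E_x)\le C\la^7\PP(U_x\cap E_x)$. Thus $\E Z^2\le C\la^7\E Z$, and Cauchy--Schwarz gives $\PP(Z>0)\ge c\la^{-7}\E Z$.
\end{proof}

\subsection{Every progression has many low terms}
Let $m=\log M$. Consider a progression $P=(x_i)_{i<M}$ as in Proposition \ref{prop:none}, whose difference has norm $e^\delta$. Set $q=\lfloor m+\delta\rfloor$, so that $m-1\le q\le L-18$, and
\[
s_0=q-6j,\quad a_0=m-(1+\vep)\la,\qquad s_1=q-(K+6)j,\quad a_1=m-(K+6)j+3\la-3 .
\]
We use \eqref{eq:mL} with Proposition \ref{prop:upper}(c) when $s_0\le m_L+\la^2$, and with Proposition \ref{prop:upper}(a) otherwise. This shows that whp
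\begin{equation}\label{eq:top}
h_{s_0}(x)\le a_0\qquad\text{for all $x\in D$ and all $q$.}
\end{equation}

Round the two ends of $P$ to a grid of mesh $e^{s_1}/L^3$, interpolate linearly, and round to $\Z^2$. The result is a \emph{sketch} $(x_i')_{i<M}$ in $D$, with $|x_i-x_i'|\le e^{s_1}/L^2$. For each $q$ there are at most $L^Ce^{2(L-q)}$ sketches. For $s_1\le r\le s_0$, the measure
\[
\pi_r:=\frac{e^{q-r}}M\sum_{i<M}\delta_{x_i'}
\]
gives mass at most $C$ to each square of level $r$. Let $\mathcal A$ be the event that $h_{s_0}\le a_0$ on the whole sketch but $\pi_{s_1}\{h_{s_1}\le a_1\}<L^{8+\vep}$.

\begin{lemma}\label{lem:sketch}
Whp, $\mathcal A$ occurs for no $q$ and no sketch.
\end{lemma}

\begin{proof}
The sketch lies in the core of $B^*=B_{q+7}(x_0')$. Condition on $\F_{B^*}$ and apply the second part of Lemma \ref{lem:short} $K$ times. Start from $W=e^{6j}$, and use the slope $\rho\in(0,1)$ defined by $a_1=a_0-\rho Kj$. Then $(1-\rho)Kj=(4+\vep)\la-6j-3$ and $(1-\rho)^2Kj\le j$. Each step multiplies our lower bound by $\exp((1-\rho^2)j-\la^{0.95})$, so the logarithm of the final bound is at least
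\[
6j+2(1-\rho)Kj-j-o(\la)\ge(8+\vep)\la .
\]
Hence $\PP(\mathcal A\,|\,\F_{B^*})\le K\exp(-L^{\gamma/2})$.

The total mass of $\pi_{s_1}$ exceeds $L^{8+\vep}$. So on $\mathcal A$, some point of the sketch has $h_{s_1}>a_1$. By \eqref{eq:psi}, one of $L^C$ deterministic points of the sketch then has $h_{s_1}\ge a_1-1$. By Lemma \ref{lem:rare}, the sum of $\PP(\mathcal A)$ over the sketches with a given $q$ is at most
\[
L^C\exp(-L^{\gamma/2}/2)\exp\big(4(L-q)-2\sqrt2\,m\big).
\]
The last factor is at most $L^C$, by \eqref{eq:mL} and $q\ge m-1$. Summing over $q$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:none}]
Let $t=s_1-\delta$, and note that $a_1+1\le t+3\la$. By \eqref{eq:top}, Lemma \ref{lem:sketch} and \eqref{eq:psi}, whp every $P$ has at least $Me^{s_1-q}L^{8+\vep}\ge e^tL^{8+\vep}$ terms $x_i$ with
\[
h_{B_{s_1}(x_i')}(x_i)\le t+3\la .
\]
For some class, at least $ce^tL^{8+\vep}$ of these terms have $B_{s_1}(x_i')$ in that class. Fix $P$ and a class, and condition on the exterior of the class. On the event just described, Lemma \ref{lem:hole} and the independence of the discs show that $P$ is covered with probability at most $\exp(-L^{1+\vep-o(1)})$. There are at most $e^{4L}$ progressions and boundedly many classes, so a union bound concludes the proof.
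\end{proof}

\section{Repairing a row: Proof of Proposition \ref{prop:row}}\label{sec:row}

Call a site \emph{light} if the system visits it at most twice, and set $\kappa=\lfloor L^{1-\vep}\rfloor$.

\begin{lemma}\label{lem:light}
Each fixed row $\Sigma$ of $\mathcal Q$ has whp at most $\kappa$ light sites.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the event that $h_r(x)\ge r-4\la$ for all $x\in\Sigma$ and $\la^4\le r<s$. In the intersection of $\Sigma$ with each square of level $r$, take a net of mesh $e^r/L^2$. This gives at most $CL^2e^{s-r}$ points. Since $h_B\ge s-\la$ on $\Sigma$, the bounds \eqref{eq:psi} and \eqref{eq:tail} yield
\[
\PP(\mathcal B^c)\le\sum_rCL^2e^{s-r}\exp\Big(-\frac{(s-r+3\la-1)^2}{s-r+C}\Big)\le CL^{-3}.
\]
For $x\in\Sigma$, form the chain from $s$ to $r_0$ with $g=2G_{r_0}$. Mark each excursion of the last disc that hits $x$ with probability $\frac12$, and mark no others. These marks have the required law. If $x$ is light, then given the paths, $V=0$ with probability at least $\frac14$. Since $t_r=r+O(1)$, Lemma \ref{lem:descent}(a) gives
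\[
\PP(x\text{ is light},\ \mathcal B)\le L^{-1+o(1)}e^{s-2h_B(x)}\le e^{-s}L^{1-2\vep+o(1)} .
\]
Sum over $x\in\Sigma$ and apply Markov's inequality.
\end{proof}

Let $\mathcal G$ be generated by the ordered list of vertical edges crossed by each excursion. Between these crossings the excursions make horizontal \emph{runs}, possibly of length zero, whose endpoints are $\mathcal G$-measurable. Given $\mathcal G$ the runs are independent, and each admissible run has probability proportional to $4^{-\text{length}}$. In particular, the visits to different rows are conditionally independent.

\begin{lemma}\label{lem:patch}
For each row $\Sigma$ of $\mathcal Q$,
\[
\PP(\Sigma\text{ is covered}\,|\,\mathcal G)\ge32^{-\kappa}\,\PP(\Sigma\text{ has at most $\kappa$ light sites}\,|\,\mathcal G).
\]
\end{lemma}

\begin{proof}
Take a configuration of runs with at most $\kappa$ light sites on $\Sigma$, and let $\mathcal Z\subset\Sigma$ be the set of unvisited sites. Since $|\Sigma|>\kappa$, each maximal interval $z_1,\dots,z_k$ of $\mathcal Z$ can be ordered so that $z_1$ has a visited neighbour $z_0\in\Sigma$. At the first visit to $z_0$, insert the detour $z_0,z_1,\dots,z_k,\dots,z_1,z_0$. Do this for all the intervals, by some fixed rule. The new configuration covers $\Sigma$ and has the same vertical edges. Its probability is at least $16^{-\kappa}$ times that of the old one.

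All sites of $\mathcal Z$ are light in the new configuration, which still has at most $\kappa$ light sites on $\Sigma$. Knowing $\mathcal Z$, we recover the old configuration by erasing the detours into $\mathcal Z$. So the map is at most $2^\kappa$-to-one, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:row}]
By Lemma \ref{lem:light} and Markov's inequality, whp the conditional probability on the right side of Lemma \ref{lem:patch} exceeds $\frac12$ for at least half of the rows. There are then at least $e^{L/3}$ such rows. Given $\mathcal G$, the probability that none is covered is at most $(1-32^{-\kappa}/2)^{e^{L/3}}$, which tends to zero because $\kappa=o(L)$.
\end{proof}

\appendix
\section{Barrier estimates}\label{sec:barrier}

\subsection{Rising heights}
We use two classical facts. First, the law of a finite sum of independent Bernoulli variables is unimodal, and each of its modes is within $1$ of its mean \cite{Da}. This applies to any law whose generating function is a polynomial with only real zeros. Second, by a theorem of Laguerre \cite[Part V]{PS}, if $\sum a_nz^n$ is a polynomial with only real zeros, then so is $\sum a_nz^n/n!$.

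\begin{lemma}\label{lem:slope}
Let $f$ be the density of $Q(\psi,t)$ on $(0,\infty)$, where $t\ge g_0$ and $\sum_i\psi_i=h^2>0$. Let $\sigma\in[1,2]$ and suppose that $k:=y-\sigma t>0$. For $v\in I_y:=[y^2,y^2+y]$, put $\Delta(v):=-yf'(v)/f(v)-\sigma$. Then
\[
\Delta\le k/t\ \text{ always},\qquad \Delta\ge1/t\ \text{ if }h\le k-2,\qquad \Delta\le0\ \text{ if }h\ge k+2C_0+3 .
\]
\end{lemma}

\begin{proof}
Let $N$ be the number of marks and $u=v/t$. Then
\begin{equation}\label{eq:density}
f(v)=\frac{e^{-u}}{v}\sum_{n\ge1}\PP(N=n)\frac{u^n}{(n-1)!}.
\end{equation}
With $\bar n:=\E[N\,|\,V=v]\ge1$, differentiation gives $\Delta=k/t-y(\bar n-1)/v$. This proves the first claim.

For any $z>0$, the terms in \eqref{eq:density} are proportional to $\PP(N=n)z^n\cdot(u/z)^{n-1}/(n-1)!$. The first factor is proportional to the law of a Bernoulli sum with mean
\[
\mu(z)=\sum_i\frac{p_iz}{1+p_i(z-1)} .
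\]
The second factor is unimodal, with a mode within $1$ of $u/z$. The product has a mode between the modes of the two factors. By the theorems of Laguerre and Rolle, its generating polynomial has only real zeros. Therefore
\begin{equation}\label{eq:nbar}
\min\{\mu(z),u/z\}-2\le\bar n\le\max\{\mu(z),u/z\}+2 .
\end{equation}
Note that $y/v\le1/y\le1/t$. If $h\le k-2$, take $z=y/h\ge1$. Then $\mu(z)\le yh/t\le u/z$, so \eqref{eq:nbar} gives $y(\bar n-1)/v\le(h+1)/t$, which is the second claim.

If $h\ge k'+2C_0$ with $k':=k+3\le y$, take $z=y/k'$. Then $p_i(z-1)\le2C_0/k'$, so
\[
\mu(z)\ge\frac yt\,\frac{h^2}{k'+2C_0}\ge\frac yt(k'+1)\ge\frac uz .
\]
Now \eqref{eq:nbar} gives $y(\bar n-1)/v\ge(k'-3)/t$, which is the third claim.
\end{proof}

\begin{lemma}\label{lem:ascent}
(a) For the stopped walk, let $x\in D$, $s\in[L/4,3L/4]$ and $a\ge\sqrt2(L-s)-3\la$. Then
\[
\PP\big(h_r(x)\le\sqrt2(L-r)+3\la\text{ for }s\le r<L,\ \ h_s(x)\ge a\big)\le L^{-2+o(1)}e^{2(L-s)-2\sqrt2a}.
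\]
(b) Consider a chain with $g=g_0$, $s-s'\ge L/10$ and $\la\le h_s\le\la^2$, and let $y=h_s+\sqrt2\,t_s$. Then the event
\[
E:=\big\{h_r\le y-\sqrt2\,t_r+2C_0+5\text{ for all }r,\ \ \sqrt V\ge y,\ \ h_{s'}\ge y-\la^{2/3}\big\}
\]
has probability at least $cL^{-2}e^{-2t_s}$.
\end{lemma}

\begin{proof}
Let $\chi$ be the symmetric tent function on $I_y$ with maximum $1$, and set $\varphi=y\chi'-\sigma\chi$, so that $|\varphi|\le4\cdot\mathbf 1_{I_y}$. Integration by parts shows that the martingale $Y_r:=\E[\varphi(V)|\F_r]$ satisfies
\[
Y_r=\E\big[\chi(V)\Delta_r(V)\,\big|\,\F_r\big],
\]
where $\Delta_r$ is the function of Lemma \ref{lem:slope} for $Q(\psi^{(r)},t_r)$, with $k_r=y-\sigma t_r$. If $h_r=0$, then $Y_r=0$.

(a) Use the chain from $L$ to $s$ with $g=\la^{3/2}$. Let $\sigma=\sqrt2$, $y_0=\sqrt2\,t_L+5\la$ and $y\in[y_0,y_0+\la]$. Then $k_r\ge\sqrt2(L-r)+4\la$ and $k_L\le6\la$. Let $\mathcal B$ be the barrier event in the statement, and stop $Y$ at the first level where the barrier fails. At that level $Y_r\ge0$ by Lemma \ref{lem:slope}, unless the height has just jumped by at least $\la^{2/3}$. On $\mathcal B$ we have $Y_s\ge\E[\chi(V)|\F_s]/g$. Optional stopping gives
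\[
g^{-1}\E[\chi(V);\mathcal B]\le Y_L+4\,\PP(\mathcal J,\ V\in I_y).
\]
There is a single excursion at level $L$, so $V$ has density at most $C_0t_L^{-2}e^{-v/t_L}$. Hence
\[
Y_L\le\frac{k_L}{t_L}\PP(V\in I_y)\le C\la L^{-2}e^{2t_L-2\sqrt2y}.
\]
By \eqref{eq:jump}, the term with $\mathcal J$ is of smaller order. Summing over $y$ in a grid of mesh $\frac1{10}$, we obtain
\begin{equation}\label{eq:window}
\PP\big(\mathcal B,\ y_0+1\le\sqrt V\le y_0+\la\big)\le L^{-2+o(1)}e^{2t_L-2\sqrt2y_0}.
\end{equation}
On $\mathcal B\cap\{h_s\ge a\}$ we have $y_0-h_s=\sqrt2g+O(\la)$. Apply Lemma \ref{lem:tilt} with $t=g$ and target $y_0+\la^{0.9}$, for which $w=O(\la^{3/4})$. It shows that, given $\F_s$, the variable $\sqrt V$ falls in the window of \eqref{eq:window} with probability at least $\exp(2g-2\sqrt2(y_0-a)-o(\la))$. Dividing \eqref{eq:window} by this bound proves (a).

(b) Write $t=t_s$ and $h=h_s$. We first bound the density $f$ of $V$ from below on $I_y$. Let $\nu=h^2/t=o(1)$, $u=v/t$ and $n=\lceil\sqrt{\nu u}\,\rceil\le2h$. Then
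\[
\PP(N=n)\ge(1-\nu)\frac{(\nu-nC_0/t)^n}{n!}\ge c\,\frac{\nu^n}{n!}.
\]
By \eqref{eq:density} and Stirling's formula, $f(v)\ge cv^{-1}e^{2\sqrt{\nu u}-u}\ge cL^{-2}e^{-2t}$.

Take $\sigma=\sqrt2-2/t$, so that $k_s=h+2$ and $k_r\le y-\sqrt2\,t_r+2$. By Lemma \ref{lem:slope}, $Y_s\ge\E\chi(V)/t\ge cL^{-2}e^{-2t}$, while $Y_r\le0$ at any level where the barrier in $E$ fails. By optional stopping, the barrier holds and $V\in I_y$ with probability at least $Y_s/4$. By \eqref{eq:jump}, removing $\mathcal J$ costs a negligible amount, and what remains is contained in $E$.
\end{proof}

\subsection{Falling heights}
\begin{lemma}\label{lem:descent}
Consider a chain with bounded $g$ and $s-s'\ge L/10$. Let $r_1=s'+\lceil\la^4\rceil$ and $U=\{V=0\}$.
\newline(a) If $|h_s-t_s|\le5\la$, then $\PP(U,\ h_r\ge t_r-5\la\text{ for }r_1\le r\le s)\le L^{-1+o(1)}e^{t_s-2h_s}$.
\newline(b) If $h_s=t_s+3\la+O(1)$, then $\PP(U)\asymp L^{-6}e^{-t_s}$. Moreover, there are events $\widehat E\in\F_{r_1}$ and $E\in\F_{s'}$ with $E\subset\widehat E$, such that
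\[
\PP(U\cap\widehat E)\ge cL^{-1}\PP(U),\qquad \PP(U\cap E)\ge c\la^{-3}\PP(U\cap\widehat E),
\]
and on $E$,
\begin{equation}\label{eq:onE}
\PP(U|\F_r)\le CL^{-3}e^{-t_r}\ \text{ for }r\ge r_1,\qquad \PP(U|\F_r)\le Ce^{-t_r}\ \text{ for }r<r_1 .
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
\Theta_r(b):=e^{-b}\prod_i\Big(1-\frac{\psi_i^{(r)}}{t_r+b}\Big).
\]
By \eqref{eq:mobius}, this is a martingale over the levels at which $t_r+b\ge C_0$. Also $\Theta_r(0)=\PP(U|\F_r)\le e^{-h_r^2/t_r}$. In both parts of the lemma $\Theta_s(0)\asymp e^{t_s-2h_s}$. For $C_0-t_r<b<b'$, integrating the derivative in $b$ gives
\begin{equation}\label{eq:ratio}
\frac{h_r^2}{(t_r+b)(t_r+b')}-1\le\frac1{b'-b}\log\frac{\Theta_r(b')}{\Theta_r(b)}\le\frac{h_r^2}{(t_r+b-C_0)(t_r+b'-C_0)}-1 .
\end{equation}

(a) For $r\ge r_1$ let $Y_r=\Theta_r(0)-\Theta_r(-14\la)$. From \eqref{eq:ratio} we read off three facts:
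\begin{itemize}
\item $Y_s\le C\la^2L^{-1}\Theta_s(0)$;
\item $Y_r\ge0$ when $h_r\ge t_r-6\la$;
\item $Y_{r_1}\ge c\la^{-2}\Theta_{r_1}(0)$ when $h_{r_1}\ge t_{r_1}-6\la$.
\end{itemize}
In addition, $Y_r\ge-L^{14}\Theta_r(0)$ always. Stop $Y$ at the first level where the barrier fails. At that level $Y_r\ge0$, unless the height has just jumped by at least $\la^{2/3}$. So the probability in (a) is at most $C\la^2(Y_s+L^{14}\PP(U\cap\mathcal J))$. By \eqref{eq:jump} with $\sigma=-1$, we have $\PP(U\cap\mathcal J)\le\exp(t_s-2h_s-c\la^{4/3})$, and (a) follows.

(b) Let $Y_r=\Theta_r(3\la)-\Theta_r(0)$ and $Y_r'=\Theta_r(0)-\Theta_r(-1)$, and set
\[
\widehat E=\{Y_r>0\text{ for }r_1\le r\le s\},\qquad E=\widehat E\cap\{Y_r'>0\text{ for }s'\le r\le r_1\}.
\]
By \eqref{eq:ratio}, on $\widehat E$ we have $h_r^2/t_r\ge t_r+3\la-C$ for $r\ge r_1$. Likewise, $Y_r'>0$ implies $h_r^2/t_r\ge t_r-C$. This proves \eqref{eq:onE}.

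By optional stopping and \eqref{eq:ratio}, $\E[Y_{r_1};\widehat E]\ge Y_s\ge\Theta_s(0)/L$. Recall that $t_{r_1}=\la^4+O(1)$. If $h_{r_1}\le t_{r_1}+\la^3$, then \eqref{eq:ratio} gives $\Theta_{r_1}(3\la)\le C\Theta_{r_1}(0)$. Otherwise it gives $\Theta_{r_1}(3\la)\le e^{-\la^2/2}\Theta_{r_1}(\la^3)$. Since $\E\Theta_{r_1}(\la^3)=\Theta_s(\la^3)\le C\Theta_s(0)$, we get
\[
\Theta_s(0)/L\le C\,\PP(U\cap\widehat E)+Ce^{-\la^2/2}\Theta_s(0),
\]
which is the first lower bound. On $\widehat E$, the bound on $h_{r_1}$ above and \eqref{eq:ratio} give $Y'_{r_1}\ge c\la^{-3}\Theta_{r_1}(0)$. Since $Y'_{s'}\le\Theta_{s'}(0)$, optional stopping shows that $\PP(U\cap E\,|\,\F_{r_1})\ge Y'_{r_1}$ on $\widehat E$. Taking expectations gives the second lower bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abe} Y. Abe. Second-order term of cover time for planar simple random walk. \emph{J. Theoret. Probab.} 34 (2021).
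\bibitem{AHS} E. A\"id\'ekon, Y. Hu and Z. Shi. Points of infinite multiplicity of planar Brownian motion: measures and local times. \emph{Ann. Probab.} 48 (2020).
\bibitem{BeKi} D. Belius and N. Kistler. The subleading order of two dimensional cover times. \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{BRZ} D. Belius, J. Rosen and O. Zeitouni. Tightness for the cover time of the two dimensional sphere. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{BeKo} I. Benjamini and G. Kozma. Arithmetic progressions in the trace of Brownian motion in space. arXiv:1810.10077.
\bibitem{BYZ} I. Benjamini, A. Yadin and O. Zeitouni. Maximal arithmetic progressions in random subsets. \emph{Electron. Comm. Probab.} 12 (2007).
\bibitem{Br} M. Bramson. Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 31 (1978).
\bibitem{Da} J. N. Darroch. On the distribution of the number of successes in independent trials. \emph{Ann. Math. Statist.} 35 (1964).
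\bibitem{DPR} A. Dembo, Y. Peres and J. Rosen. How large a disc is covered by a random walk in $n$ steps? \emph{Ann. Probab.} 35 (2007).
\bibitem{DPRZ1} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Thick points for planar Brownian motion and the Erd\H os--Taylor conjecture on random walk. \emph{Acta Math.} 186 (2001).
\bibitem{DPRZ2} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Cover times for Brownian motion and random walks in two dimensions. \emph{Ann. of Math.} 160 (2004).
\bibitem{DRZ} A. Dembo, J. Rosen and O. Zeitouni. Limit law for Brownian cover time of the two-dimensional torus. arXiv:2610.03555.
\bibitem{Ki} N. Kistler. Derrida's random energy models. In \emph{Correlated Random Systems: Five Different Methods}, Lecture Notes in Math. 2143, Springer, 2015.
\bibitem{KMY} P. Kosenko, J. M. Medina and A. Yavicoli. Point configurations in Brownian traces. arXiv:2610.04000.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
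\bibitem{Pe} R. Pemantle. The probability that Brownian motion almost contains a line. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
\bibitem{PS} G. P\'olya and G. Szeg\H o. \emph{Problems and Theorems in Analysis II}. Springer, 1976.
\bibitem{Ro} J. Rosen. Tightness for thick points in two dimensions. arXiv:2203.14394.
\end{thebibliography}
\end{document}
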